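\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sH}{\mathsf{H}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\sgn}{sgn}

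\title[Counting cuspidal representations]{Counting cuspidal representations with Steinberg components for simply connected groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a split simply connected almost simple group and $X$ a curve over $\mathbb{F}_q$. We count the cuspidal automorphic representations of $G$ that are Steinberg on a nonempty set of places and have standard parahoric level elsewhere. Over $\mathbb{F}_{q^m}$ the count is an integer combination of $m$-th powers of Weil numbers. This proves, for all such $G$, the analogue of the case of Deligne's counting conjecture that Deligne and Flicker established for $GL_n$.

We first express the count as a sum of $L$-values over semisimple conjugacy classes of finite reductive groups. This formula is unconditional, and holds in every characteristic and at every level.

We then lift the summands to characters of algebraic groups, using the linear approximation to Frobenius of Bezrukavnikov, Finkelberg, Kazhdan and Morton-Ferguson. The lifts for all $m$ come from one matrix, and this matrix produces the Weil numbers.
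\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Given a smooth projective geometrically connected curve $X$ over $k=\mathbb{F}_q$, one can count cuspidal automorphic representations with prescribed local behaviour, and repeat the count over each field $k_m=\mathbb{F}_{q^m}$. Drinfeld \cite{Dr} found that for unramified representations of $GL_2$ the answer varies with $m$ like the number of points of a variety. Deligne \cite{D} conjectured that this persists for $GL_n$ with ramification. We study the same question for other groups.

Let $G$ be a split simply connected almost simple group over $k$, of rank $r$, with set of simple roots $\Pi$. For $J\subset\Pi$ let $P_J=G_JU_J$ be the standard parabolic subgroup, with Levi factor $G_J$. Let $K$ be the function field of $X$ and $S$ a nonempty finite set of places. Put $Y=X\setminus S$, $\cO=\cO(Y)$ and $\hat\cO=\prod_{v\notin S}\cO_v$. For an open subgroup $\cK\subset G(\hat\cO)$ define
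\[
\nu(\cK)=\sum_\pi m(\pi)\dim(\pi^S)^{\cK}.
\]
Here $\pi$ runs over the cuspidal representations whose component at every $v\in S$ is the Steinberg representation, and $m(\pi)$ is the cuspidal multiplicity.

Choose a finite, possibly empty, set $R$ of closed points of $Y$, and subsets $I(v)\subset\Pi$ for $v\in R$. Let $\cK$ consist of the elements whose reduction at each $v\in R$ lies in $P_{I(v)}$. Pull these data back to $X\otimes k_m$, write $S_m$ and $R_m$ for the resulting sets of places, and let $\nu_m$ be the resulting count. The analogue of Deligne's prediction is the following.

\begin{conjecture}\label{conj}
There are integers $n_i$ and $q$-Weil integers $\beta_i$, finite in number, such that $\nu_m=\sum_i n_i\beta_i^m$ for all $m\ge1$.
\end{conjecture}

For $GL_n$, Deligne and Flicker \cite{DF} proved the corresponding statement for $R=\emptyset$ and $|S|\ge2$. They transfer to a division algebra, which has no counterpart for most $G$. Flicker \cite{Fl} treated $GL_2$ with one Steinberg place, and Yu \cite{Y1} treated unramified representations of $GL_n$. For general $G$, Yu \cite{Y2} studied Deligne--Lusztig types in general position. The closest earlier work is that of Fukayama \cite{Fu}. Assuming a conjectural trace formula, he computes the count for simply connected groups, and he examines its behaviour under base change for particular groups.

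\begin{theorem}\label{thm:main}
Conjecture \ref{conj} is true for every $G$, every $q$ and every nonempty $S$. More precisely, there are explicit finite-dimensional $\Z/2$-graded spaces $\cH_J$ with even operators $\Theta_J$, independent of $m$, such that
\begin{equation}\label{eq:main}
1+(-1)^{r|S_m|}\nu_m=\sum_{J\subset\Pi}(-1)^{|J|}\str(\Theta_J^m,\cH_J).
\end{equation}
\end{theorem}

The first step is a formula at arbitrary level. Given $\cK$, let $\rho$ be the permutation representation on $G(\hat\cO)/\cK$, and let $\rho_J$ be its subspace of $U_J(\hat\cO)$-invariants. Set
\begin{equation}\label{eq:LJ}
\cL_J=\sum_s L_S(M_{G_{J,s}})\,\tr(s,\rho_J).
\end{equation}
Here $s$ runs over the semisimple conjugacy classes of $G_J(k)$, and $G_{J,s}$ is the centralizer. The number $L_S(M_H)$ is the $L$-value of Gross's motive of $H$, recalled in Section \ref{sec:motive}.

\begin{theorem}\label{thm:mult}
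For every open subgroup $\cK\subset G(\hat\cO)$,
\[
1+(-1)^{r|S|}\nu(\cK)=\sum_{J\subset\Pi}(-1)^{r-|J|}\cL_J .
\]
If $|S|\ge2$, only the term $J=\Pi$ can be nonzero.
\end{theorem}

Formulas of this kind are due to Gross and Pollack \cite{GP} over $\mathbb{Q}$. Over function fields, Gross \cite{G2} and Fukayama \cite{Fu} derive them from a simple trace formula that they assume. We avoid that assumption by computing an Euler characteristic on a product of buildings.

Theorem \ref{thm:mult} does not visibly imply Conjecture \ref{conj}. The $L$-values have denominators, and the number of classes with a given centralizer is not of the required form. For $SL_2$ and odd $q$, for instance, $(q^m-1)/2$ classes have a nonsplit torus as centralizer.

We sum over all classes at once, using an idea of Bezrukavnikov, Finkelberg, Kazhdan and Morton-Ferguson \cite{BFKM}. They regard a Brauer character as a function on the fixed points of the $q$-th power map on $T/W$. They lift it to the algebraic group by writing Frobenius as a matrix in a basis of $\Z[T]$ over $\Z[T]^W$ and taking the trace. The numerators in \eqref{eq:LJ} lift in the same way. We keep the whole matrix, because the matrix for $q^m$ is a twisted product of $m$ copies of the matrix for $q$. Composing it with division of weights by $q$ gives $\Theta_J$.

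Our results concern automorphic representations counted with multiplicity. We do not translate them into counts of local systems for the dual group, and we do not treat $S=\emptyset$.

Section \ref{sec:approx} constructs $\Theta_J$, and Section \ref{sec:mult} proves Theorem \ref{thm:mult}. Section \ref{sec:proof} proves Theorem \ref{thm:main}, and Section \ref{sec:examples} gives examples.

\section{Setup}

\subsection{Preliminaries}
Let $p$ be the characteristic of $k$. Let $T$ be the split maximal torus of $G$, with Weyl group $W$ and standard parabolic subgroups $W_J$. The derived group of each $G_J$ is simply connected, so centralizers of semisimple elements of $G_J$ are connected. For a reductive group $H$, let $a(H)$ be the dimension of its maximal split central torus. Thus $a(G_J)=r-|J|$.

Choose an effective divisor $D$ on $Y$ such that $\rho$ factors through $G(\cO_D)$. By Lang's theorem and Hensel's lemma, a torsor under a connected smooth $k$-group is trivial over $D$. So for a $G_J$-torsor $\cE$ on $Y$, the group $\Aut\cE$ acts on $\rho_J$, and the action is well defined up to isomorphism.

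\subsection{The motive of a reductive group}\label{sec:motive}
Let $H$ be a connected reductive group over $k$. Let $\bigoplus_d V_d$ be the graded space of indecomposable invariants of its absolute Weyl group, acting on polynomial functions on the cocharacter space. Frobenius acts on $V_d$ by a rational operator $\sigma$ of finite order. Following \cite{G1}, let $M_H=\bigoplus_dV_d$, with the operator $F$ that acts on $V_d$ by $q^{d-1}\sigma$.

Let $\sH=H^1_c(Y_{\bar k},\overline{\mathbb{Q}}_\ell)$ with its geometric Frobenius $F$, and identify $\overline{\mathbb{Q}}_\ell$ with $\C$. The value at $0$ of the $L$-function of $M_H$, with the factors at $S$ removed, is
\begin{equation}\label{eq:Lvalue}
L_S(M_H)=\frac{\det(1-F\otimes F,\ M_H\otimes\sH)}{\det(1-qF,\ M_H)} .
\end{equation}
If $|S|\ge2$, then $1$ is an eigenvalue of $F$ on $\sH$. If $a(H)>0$, then $1$ is an eigenvalue of $F$ on $M_H$. So $L_S(M_H)=0$ when both hold. In particular $\cL_J=0$ for $|S|\ge2$ and $J\ne\Pi$.

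\subsection{Cohomology of arithmetic groups}
We use the following theorem. In it one may count either discrete or cuspidal representations, since a discrete automorphic representation with a tempered local component is cuspidal.

\begin{theorem}[Harder \cite{H3}]\label{thm:harder}
Let $\Gamma_\cK=G(K)\cap\cK$. Then $H^i(\Gamma_\cK,\C)=0$ for $i\ne0,r|S|$, and $H^{r|S|}(\Gamma_\cK,\C)$ has finite dimension $\nu(\cK)$.
\end{theorem}

Write $\chi(\Gamma,V)=\sum_i(-1)^i\dim H_i(\Gamma,V)$, and define
\[
\chi_J=\sum_{\cE\in H^1(Y,G_J)}\chi(\Aut\cE,\rho_J).
\]

\begin{lemma}\label{lem:chi}
The number $\chi_J$ is well defined. We have $\chi_\Pi=1+(-1)^{r|S|}\nu(\cK)$. If $|S|\ge2$ and $J\ne\Pi$, then $\chi_J=0$.
\end{lemma}

\begin{proof}
The set $H^1(K,-)$ is trivial for simply connected groups \cite{H2} and for split tori, hence for $G_J$. So $H^1(Y,G_J)$ is a class set, and it is finite \cite{H1}. For $J=\Pi$ it is a point by strong approximation. The formula for $\chi_\Pi$ now follows from Shapiro's lemma and Theorem \ref{thm:harder}.

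For general $J$, let $\Gamma=\Aut\cE$, and let $\Gamma'$ be its intersection with the derived group. A product of congruence subgroups of the simple factors has finite index in $\Gamma'$ and acts trivially on $\rho_J$. So $H_*(\Gamma',\rho_J)$ has finite dimension by Theorem \ref{thm:harder}. The quotient $\Gamma/\Gamma'$ is finitely generated abelian, of rank $(r-|J|)(|S|-1)$. If this rank is positive, every finite-dimensional module over it has Euler characteristic $0$. Apply the Hochschild--Serre spectral sequence.
\end{proof}

\section{The linear approximation to Frobenius}\label{sec:approx}

In this section $J$ is fixed, and $\cK$ is given by $R$ and the sets $I(v)$. We write $\cL_J(m)$ for the sum \eqref{eq:LJ} formed over $k_m$.

\subsection{Local values}
Let $N=\C[X^*(T)]$ and $A=N^{W_J}$, and let $\psi$ be the endomorphism $e^\lambda\mapsto e^{q\lambda}$ of $N$. Fix an embedding $\bar k^\times\hookrightarrow\C^\times$. It identifies the semisimple classes of $G_J(k_m)$ with the fixed points of $\psi^m$ on $\operatorname{Spec}A$.

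The ring $A$ is a polynomial ring over a Laurent polynomial ring, so its module of differentials $\Omega$ is free. For $I\subset\Pi$ put
\[
N_I=(N\otimes\C[W/W_I])^{W_J}.
\]
This is a direct sum of invariant rings of parabolic subgroups of $W_J$, so it is free over $A$ by \cite{St}. Pullback by $\psi$ acts semilinearly on $\Omega$ and on $N_I$. It therefore acts linearly on their fibres at a fixed point $s$.

Choose a complex point $t$ of $T$ above $s$, and $w\in W_J$ with $t^q=wt$. The stabilizer $W_t\subset W_J$ is the Weyl group of $G_{J,s}$. Its roots are the roots of $G_J$ that are trivial on $t$, and the coset of $w$ describes the action of Frobenius.

\begin{lemma}\label{lem:local}
Let $s$ be a fixed point of $\psi$.
\begin{enumerate}
\item On the fibre $\Omega_s$, the operator $q^{-1}\psi$ has the same characteristic polynomial as $F$ on $M_{G_{J,s}}$.
\item The trace of $\psi$ on $(N_I)_s$ is the trace of $s$ on $\C[(G/P_I)(k)]^{U_J(k)}$.
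\end{enumerate}
In both cases the result is a polynomial in $q$ determined by $w$ and $W_t$.
\end{lemma}

\begin{proof}
Let $\mathfrak t$ be the complex cocharacter space. The exponential map at $t$ identifies a neighbourhood of $s$ with a neighbourhood of the origin in $\mathfrak t/W_t$, and $\psi$ with the map induced by $qw^{-1}$. The cotangent space is $\bigoplus V_d$, and $\psi$ acts on $V_d$ by $q^d\sigma^{\pm1}$. Since $\sigma$ is rational of finite order, the sign does not matter. This proves (1).

In the same coordinates $(N_I)_s=(\mathcal C\otimes\C[W/W_I])^{W_t}$, where $\mathcal C$ is the coinvariant algebra of $W_t$. In degree $d$, the operator $\psi$ is $q^d$ times the action of $w^{\pm1}$. By the Bruhat decomposition, the representation in (2) is the permutation representation on the $k$-points of
\[
\bigsqcup_{y\in W_J\backslash W/W_I}G_J/(G_J\cap yP_Iy^{-1}).
\]
The fixed locus of $s$ on this variety is a disjoint union of flag varieties of $G_{J,s}$, indexed by $W_t\backslash W/W_I$. By Borel's presentation its cohomology is $(\mathcal C\otimes\C[W/W_I])^{W_t}$, with the same action of Frobenius up to replacing $w$ by $w^{-1}$. The Grothendieck--Lefschetz formula gives (2).
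\end{proof}

For $J=\Pi$, part (2) is a case of \cite[\S2.3]{BFKM}, which goes back to \cite{J}.

\begin{defn}\label{def:V}
Let
\[
\cV=\Lambda^\bullet_A(\Omega\otimes\sH)\otimes_A\bigotimes_{y\in R(\bar k)}N_{I(y)},
\]
graded by the parity of the exterior degree. Let $\Phi$ be the following $\psi$-semilinear endomorphism of $\cV$. On the first factor it is the exterior power of $q^{-1}\psi\otimes F$. On the second it applies $\psi$ to every $N_{I(y)}$ and permutes the factors by the action of Frobenius on $R(\bar k)$.
\end{defn}

The places in $R_m$ are the cycles of the $m$-th power of Frobenius on $R(\bar k)$. At a fixed point of $\psi^m$, a cycle of length $d$ contributes the factor $\tr(\psi^{md},(N_I)_s)$ to the trace of $\Phi^m$. So \eqref{eq:Lvalue} and Lemma \ref{lem:local}, applied over $k_m$ and $k_{md}$, give
\begin{equation}\label{eq:fixed}
\cL_J(m)=\sum_{s\in\operatorname{Fix}(\psi^m)}\frac{\str(\Phi^m,\cV_s)}{\det(1-\psi^m,\Omega_s)} .
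\end{equation}

Choose a homogeneous basis $e_1,\dots,e_b$ of $\cV$ and write $\Phi(e_j)=\sum_ie_i\tilde\phi_{ij}$. The matrix $\tilde\phi$ is the $A$-linear approximation to Frobenius. The matrix of $\Phi^m$ is
\[
\tilde\phi_m=\tilde\phi\cdot\psi(\tilde\phi)\cdots\psi^{m-1}(\tilde\phi).
\]
Thus the numerator in \eqref{eq:fixed} is the value at $s$ of the single element $\str\tilde\phi_m\in A$.

\subsection{Summing over semisimple classes}
Define a linear map $\Theta\colon N\to N$ by $\Theta(e^{q\lambda})=e^\lambda$, and $\Theta(e^\mu)=0$ if $\mu\notin qX^*(T)$. It commutes with $W$ and satisfies
\begin{equation}\label{eq:proj}
\Theta(x)\,y=\Theta(x\,\psi(y)).
\end{equation}
Fix a $W$-invariant norm on weights. Let $N_c$ be the span of the $e^\lambda$ with $\|\lambda\|\le c$, and let $N_c^-\subset N_c$ be the subspace where $W_J$ acts by the sign character.

\begin{lemma}\label{lem:trace}
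Let $f\in A\cap N_{(q-1)c}$. Then $x\mapsto\Theta(xf)$ preserves $N_c^-$, and its trace there is
\[
(-1)^r\sum_{s\in\operatorname{Fix}(\psi)}\frac{f(s)}{\det(1-\psi,\Omega_s)} .
\]
\end{lemma}

\begin{proof}
The first claim is clear. Write $f=\sum f_\mu e^\mu$. For $w\in W_J$, the trace of $x\mapsto w^{-1}\Theta(xf)$ on $N_c$ is $\sum_{\|\lambda\|\le c}f_{(qw-1)\lambda}$. The terms with $\|\lambda\|>c$ are zero, so we may sum over all $\lambda$. The result is the average of $f$ over the finite group $\{t: t^q=wt\}$, whose order is
\[
\det(q-w)=(-1)^r\sgn(w)\det(1-qw^{-1}).
\]
Now average over $w$ against the sign character, and group the points $t$ into orbits. The trace on $N_c^-$ becomes
\[
(-1)^r\sum_s f(s)\,\frac1{|W_t|}\sum_{w:\ t^q=wt}\frac1{\det(1-qw^{-1})},
\]
where $t$ is one point above $s$. The inner sum runs over a coset of $W_t$. Molien's formula for this coset is an identity of rational functions in $q$. It evaluates the inner average as $\prod_d\det(1-q^d\sigma,V_d)^{-1}$, which is $\det(1-\psi,\Omega_s)^{-1}$.
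\end{proof}

Choose $c$ such that every entry of $\tilde\phi$ lies in $N_{(q-1)c}$.

\begin{defn}
Let $\cH_J$ be the space of row vectors of length $b$ with entries in $N_c^-$, graded by the parities of the $e_i$. Put $\Theta_J(x)=\Theta(x\tilde\phi)$, where $\Theta$ is applied to each entry.
\end{defn}

\begin{prop}\label{prop:operator}
For all $m\ge1$ we have $\cL_J(m)=(-1)^r\str(\Theta_J^m,\cH_J)$.
\end{prop}

\begin{proof}
By \eqref{eq:proj}, $\Theta_J^m(x)=\Theta^m(x\tilde\phi_m)$. The weights in $\tilde\phi_m$ have norm at most
\[
(1+q+\dots+q^{m-1})(q-1)c=(q^m-1)c.
\]
So Lemma \ref{lem:trace} applies to the diagonal entries of $\tilde\phi_m$, with $q^m$ in place of $q$ and the same $c$. Sum over these entries with signs and compare with \eqref{eq:fixed}.
\end{proof}

\begin{remark}
The sum \eqref{eq:fixed} has the form of the holomorphic Lefschetz formula \cite{AB}, and $\Theta$ plays the role of Dwork's operator \cite{Dw}. The sum in Lemma \ref{lem:trace} also computes the multiplicity of the Steinberg module in the restriction of $f$ to $G_J(k)$. In that form the lemma is close to the multiplicity formulas of \cite{Ch,J}.

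For the module $N$ over $N^W$ one may use the Kazhdan--Lusztig--Steinberg basis. The trace of the matrix of $\psi$ is then the lift of the permutation module on $(G/P_\emptyset)(k)$ constructed in \cite{BFKM}.
\end{remark}

\section{Proof of the multiplicity formula}\label{sec:mult}

Now $\cK$ is arbitrary. We will prove that for every $J$,
\begin{equation}\label{eq:star}
\sum_{I\subset J}(-1)^{|J|-|I|}\chi_I=(-1)^{r-|J|}\cL_J .
\end{equation}
M\"obius inversion and Lemma \ref{lem:chi} then give Theorem \ref{thm:mult}. If $|S|\ge2$ and $J\ne\Pi$, both sides of \eqref{eq:star} vanish. So we assume that $J=\Pi$ or $|S|=1$.

\subsection{The unstable locus}
Fix a $G_J$-torsor $\cE$ on $Y$ with a generic trivialization, and put $\Gamma=\Aut\cE\subset G_J(K)$. Let $\cB_v$ be the Bruhat--Tits building of the derived group of $G_J$ over $K_v$, and let $\cB=\prod_{v\in S}\cB_v$. Under our assumption, every character of $G_J$ maps $\Gamma$ into $k^\times$. Hence $\Gamma$ acts on $\cB$ with finite stabilizers, and the stabilizer of a cell fixes it pointwise. Let $\Delta$ be the spherical building of $G_J$ over $K$, and $\hat\Delta$ the Euclidean cone over it.

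For $v\notin S$ the torsor $\cE$ determines a $\Gamma$-fixed vertex $x_v\in\cB_v$. So a point $x\in\cB$ has a coordinate $x_v$ at every place. Let $\mathfrak a$ be the standard apartment, with the standard Borel subgroup fixing its dominant chamber at infinity. Let $\mathsf r_v\colon\cB_v\to\mathfrak a$ be the retraction from that chamber. Points of $\hat\Delta$ have the form $g\xi$, with $g\in G_J(K)$ and $\xi\in\mathfrak a^*$ dominant. Fix a regular dominant $\theta\in\mathfrak a$ and define
\[
h(g\xi,x)=\sum_v\deg(v)\,\langle\xi,\mathsf r_v(g^{-1}x_v)\rangle,\qquad \ell(g\xi)=\langle\xi,\theta\rangle .
\]
By the product formula, $h$ is well defined and $\Gamma$-invariant. Identify $\Delta$ with $\{\ell=1\}$. For a vertex $P$ of $\Delta$ write $h_P=h(P,\cdot)$. We use four standard properties.

\begin{enumerate}
\item[(H1)] Each $h_P$ is concave on $\cB$ and affine on cells. Indeed, it is a sum of negative multiples of Busemann functions and a constant.
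\item[(H2)] The functions $h(\cdot,x)$ and $\ell$ are linear on simplicial cones. On each apartment of $\hat\Delta$, the first is concave and the second is convex. It suffices to check this across a wall, where it reduces to rank one.
\item[(H3)] For $c\in\mathbb R$, only finitely many $P$ satisfy $h_P\ge c$ somewhere on a given bounded set. Indeed, a projective space has finitely many $K$-points of bounded height.
\item[(H4)] The set where $h_P\le1$ for all $P$ is compact modulo $\Gamma$. This is reduction theory \cite{H1}.
\end{enumerate}

Subdivide $\cB$ along the hyperplanes $h_P=1$. By (H3) the subdivision is locally finite. For a simplex $\tau$ of $\Delta$, let $\cB_\tau$ be the subcomplex where $h_P\ge1$ for all vertices $P$ of $\tau$. Put
\[
\cB^u=\bigcup_\tau\cB_\tau,\qquad \cZ=\bigcup_\tau\cB_\tau\times\tau\subset\cB\times\Delta .
\]
By (H4), there are finitely many $\Gamma$-orbits of cells outside $\cB^u$. The next statement is an equivariant form of the description of the unstable locus due to Serre and Quillen; see \cite{Gra}.

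\begin{prop}\label{prop:unstable}
If $\gamma\in\Gamma$ has finite order, the projections
\[
(\cB^u)^\gamma\longleftarrow\cZ^\gamma\longrightarrow\Delta^\gamma
\]
induce isomorphisms on homology.
\end{prop}

\begin{proof}
Filtering by the cells of the target, it suffices to show that the fibres are contractible.

The fibre over an interior point of a simplex $\tau$ of $\Delta^\gamma$ is $\cB_\tau^\gamma$, which is convex by (H1). To see that it is nonempty, start at a point of $\cB^\gamma$ and move in every factor towards the barycentre of $\tau$ at infinity. This ray is fixed by $\gamma$. Along it, $h_P$ tends to $+\infty$ for every vertex $P$ of $\tau$.

The fibre over $x\in(\cB^u)^\gamma$ is $\Delta_x^\gamma$, where $\Delta_x$ is the finite full subcomplex on the vertices with $h_P(x)\ge1$. Consider
\[
\Xi=\{\xi\in\hat\Delta:\ h(\xi,x)\ge\max(\ell(\xi),1)\}.
\]
It is nonempty and $\gamma$-stable, and it is convex by (H2). By (H3) the numbers $h_P(x)$ are bounded above, so $h(\cdot,x)$ is upper semicontinuous and $\Xi$ is closed. The cone $\hat\Delta$ is a complete CAT(0) space, so $\Xi$ has a unique point nearest to the apex. Thus $\Xi^\gamma$ is nonempty and convex, hence contractible.

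Write a point of $\Xi^\gamma$ as a positive combination of vertices. At least one of them has $h_P(x)\ge1$. Discarding the others and rescaling defines a retraction $\Xi^\gamma\to\Delta_x^\gamma$. So $\Delta_x^\gamma$ is contractible.
\end{proof}

\subsection{The mass formula}
We use $\ell^2$-Betti numbers of groups and of complexes of modules, as in \cite[Chapter 6]{Lu}. We write $\chi^{(2)}$ for their alternating sum when it is absolutely convergent. We need the following facts.
\begin{itemize}
\item The number $\chi^{(2)}$ is additive in exact triangles. A permutation module with stabilizer $Z'$ has the $\ell^2$-Betti numbers of $Z'$.
\item A group with an infinite amenable normal subgroup has vanishing $\ell^2$-Betti numbers \cite[Theorem 7.2]{Lu}.
\item Let $Z$ act with finite stabilizers on a finite-dimensional complex, or on a pair. If $\sum|Z_\sigma|^{-1}$ converges, the sum being over orbits of cells, then $\chi^{(2)}=\sum(-1)^{\dim\sigma}|Z_\sigma|^{-1}$ \cite[Theorem 6.80]{Lu}.
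\end{itemize}

We also need three arithmetic results. Let $H$ be a connected reductive $K$-group with $a(H)=0$, unramified outside $S$. Let $\pi$ be the finite group of Galois coinvariants of its algebraic fundamental group, and let $\pi_v$ be the torsion subgroup of the local coinvariants. Give $H(K_v)$ the Euler--Poincar\'e measure of \cite{Se} for $v\in S$. For $v\notin S$, give hyperspecial subgroups volume $1$.

\begin{enumerate}
\item[(M1)] The volume of $H(K)\backslash H(\mathbb A)$ is
\[
L_S(M_H)\,\tau(H)\Big/\prod_{v\in S}|H^1(K_v,H)|,
\]
where $\tau$ is the Tamagawa number \cite[Theorem 9.9]{G1}. The motive is unchanged by inner twisting.
\item[(M2)] We have $\tau(H)=|\pi|/|\ker^1(K,H)|$, where $\ker^1$ denotes the locally trivial classes \cite{GL,Ro}.
\item[(M3)] There are bijections $H^1(K_v,H)\cong\pi_v$, and the sequence
\[
H^1(K,H)\to\bigoplus_v\pi_v\to\pi
\]
is exact. This is Kottwitz's sequence; see \cite{Th,BK} for function fields.
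\end{enumerate}

The computation below is the usual stabilization with Euler--Poincar\'e measures \cite{Ko,GP}.

\begin{prop}\label{prop:mass}
Let $H$ be a connected reductive group over $k$. For every $H$-torsor $\cF$ on $Y$, the number $\chi^{(2)}(\Aut\cF)$ is defined, and
\[
\sum_{\cF\in H^1(Y,H)}\chi^{(2)}(\Aut\cF)=(-1)^{a(H)}L_S(M_H).
\]
\end{prop}

\begin{proof}
First suppose $a(H)=0$. Let $\eta\in H^1(K,H)$ be the generic fibre of $\cF$, and $H_\eta$ the inner form that it defines. Then $\Aut\cF$ is a lattice in $\prod_{v\in S}H_\eta(K_v)$ by \cite{H1}. Let it act on the product of the extended buildings, suitably subdivided. The cell formula shows that $\chi^{(2)}(\Aut\cF)$ is its covolume for the Euler--Poincar\'e measure.

The classes $\eta$ that occur are those trivial at all $v\notin S$. The torsors with a given $\eta$ form the class set of $H_\eta$. So (M1) turns our sum into
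\[
L_S(M_H)\prod_{v\in S}|\pi_v|^{-1}\sum_\eta\tau(H_\eta).
\]
We may assume $L_S(M_H)\ne0$. Then no Euler factor at $S$ vanishes, so the centre of $H$ is anisotropic at each $v\in S$. Hence $\pi_v\to\pi$ is surjective for these $v$. By (M3), the classes $\eta$ have exactly $\prod_{v\in S}|\pi_v|/|\pi|$ different localizations. By (M2) and twisting, the sum of $\tau(H_\eta)$ over the classes with a given localization is $|\pi|$. This proves the formula.

Now suppose $a=a(H)>0$, and let $C\cong\mathbb G_m^a$ be the split central torus. If $|S|\ge2$, then $C(\cO)$ is an infinite central subgroup of each $\Aut\cF$, and both sides vanish.

If $|S|=1$, then $\operatorname{Br}(Y)=0$, so every $H/C$-torsor $\bar\cF$ lifts to $H$. Its lifts form a principal homogeneous set under $\Pic(Y)^a$. The group $\Aut\bar\cF$ acts on this set, and the stabilizer of $\cF$ is $\Aut\cF/(k^\times)^a$. So the torsors above $\bar\cF$ contribute
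\[
\big(|\Pic Y|/(q-1)\big)^a\,\chi^{(2)}(\Aut\bar\cF).
\]
By \eqref{eq:Lvalue}, the first factor equals $(-1)^aL_S(M_C)$. Since $M_H=M_C\oplus M_{H/C}$, the result follows from the first case.
\end{proof}

\subsection{The contribution of a conjugacy class}
Let $\gamma\in\Gamma$ have finite order, with centralizer $Z$ in $\Gamma$. Define
\[
e(\gamma)=\sum_\sigma\frac{(-1)^{\dim\sigma}}{|Z_\sigma|},
\]
where $\sigma$ runs over the $Z$-orbits of cells of $\cB^\gamma$ outside $\cB^u$. The sum is finite, because there are finitely many $\Gamma$-orbits of pairs consisting of a cell outside $\cB^u$ and an element of its stabilizer.

\begin{prop}\label{prop:class}
If $p$ divides the order of $\gamma$, then $e(\gamma)=0$. Otherwise, let $H$ be the centralizer of $\gamma$ in $G_J$. Then
\[
e(\gamma)=(-1)^{a(H)-a(G_J)}\chi^{(2)}(Z).
\]
\end{prop}

\begin{proof}
The number $e(\gamma)$ is the $\ell^2$-Euler characteristic of the pair $(\cB^\gamma,(\cB^u)^\gamma)$ of $Z$-spaces. The space $\cB^\gamma$ is nonempty and convex. By Proposition \ref{prop:unstable} we may replace the chain complex of $(\cB^u)^\gamma$ by that of $\Delta^\gamma$.

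Suppose the $p$-part $u$ of $\gamma$ is nontrivial. It lies in the derived group, which is simply connected, and $[K:K^p]=p$. By Gille's theorem \cite{Gi}, $u$ therefore lies in the unipotent radical of a $K$-parabolic subgroup. By \cite[Proposition 3.1]{BT}, such a subgroup $P$ can be chosen to contain the normalizer of $\langle u\rangle$.

Thus $\gamma$ fixes the simplex of $P$. It fixes no opposite simplex, since otherwise $u$ would lie in a Levi subgroup of $P$. So $\Delta^\gamma$ contains the barycentre of this simplex and none of its antipodes, and it contracts to the barycentre along geodesics. The pair is therefore acyclic, and $e(\gamma)=0$.

Now suppose $\gamma$ has order prime to $p$, so that it is semisimple. A $K$-parabolic subgroup $P$ containing $\gamma$ has a maximal $K$-torus containing $\gamma$. Hence $P$ is defined by a $K$-cocharacter $\lambda$ of $H$, and $P\cap H$ is a parabolic subgroup of $H$.

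If $P\cap H\ne H$, the unipotent radical of $P\cap H$ is split and nontrivial. It meets $Z$ in an infinite nilpotent normal subgroup of $Z\cap P$. So the stabilizer of this simplex has vanishing $\ell^2$-Betti numbers.

If $P\supset H$, then $\lambda$ lies in the split central torus of $H$. The simplices of this kind triangulate a sphere $\Sigma$ of dimension $a(H)-a(G_J)-1$, on which $Z$ acts trivially.

It follows that $\Delta^\gamma$ and $\Sigma$ have the same $\ell^2$-Betti numbers. The group $Z$ is the automorphism group of a torsor as in Proposition \ref{prop:mass} (see Section \ref{sec:star}), so $\chi^{(2)}(Z)$ is defined. We obtain $e(\gamma)=(1-\chi(\Sigma))\chi^{(2)}(Z)$, as claimed.
\end{proof}

\subsection{Proof of \eqref{eq:star}}\label{sec:star}
We compute the Euler characteristic of the equivariant homology $H_*^\Gamma(\cB,\cB^u;\rho_J)$ in two ways, and sum over $\cE$.

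For the first computation, $\cB$ is contractible and contributes $\chi_J$. By Proposition \ref{prop:unstable} with $\gamma=1$, we may replace $\cB^u$ by $\Delta$. Simplices of type $I\subsetneq J$ have dimension $|J|-|I|-1$. Flag varieties are proper, so a parabolic reduction of $\cE$ over $K$ extends over $Y$. Hence the orbits of simplices of type $I$, taken over all $\cE$, correspond to torsors on $Y$ under $G_J\cap P_I$. Their stabilizers are the automorphism groups of these torsors.

Since $Y$ is affine, these torsors correspond bijectively to $G_I$-torsors. The automorphism group is an extension of that of the $G_I$-torsor by a locally finite $p$-group, and this $p$-group surjects onto $(G_J\cap U_I)(\cO_D)$. Its homology with coefficients in $\rho_J$ is therefore $\rho_I$, in degree $0$. So the first computation gives the left side of \eqref{eq:star}.

For the second computation we count cells, as in \cite{Br}:
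\[
\sum_{\sigma\in\Gamma\backslash(\cB\setminus\cB^u)}\frac{(-1)^{\dim\sigma}}{|\Gamma_\sigma|}\sum_{\gamma\in\Gamma_\sigma}\tr(\gamma,\rho_J)
=\sum_{[\gamma]}e(\gamma)\tr(\gamma,\rho_J).
\]
Here $[\gamma]$ runs over the conjugacy classes of finite order in $\Gamma$. By Proposition \ref{prop:class}, only those of order prime to $p$ contribute.

The image of such a $\gamma$ in $T/W_J$ is algebraic over $k$, hence constant. It determines a semisimple class $s$ of $G_J(k)$. The geometric conjugacy class of $s$ is closed and isomorphic to $G_J/G_{J,s}$. So $\gamma$ is the same as a reduction of $\cE$ to $G_{J,s}$.

Thus the pairs $(\cE,[\gamma])$ with invariant $s$ correspond to $G_{J,s}$-torsors $\cF$ on $Y$, and $Z=\Aut\cF$. Since $\cF$ is trivial over $D$, we have $\tr(\gamma,\rho_J)=\tr(s,\rho_J)$. By Propositions \ref{prop:mass} and \ref{prop:class}, the class $s$ contributes
\[
(-1)^{a(G_J)}L_S(M_{G_{J,s}})\tr(s,\rho_J).
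\]
The sum over $s$ is the right side of \eqref{eq:star}. This proves Theorem \ref{thm:mult}. \qed

\section{Proof of the counting conjecture}\label{sec:proof}

\subsection{The trace formula}
Apply Theorem \ref{thm:mult} to $X\otimes k_m$ and substitute Proposition \ref{prop:operator}. This gives \eqref{eq:main}.

Let $\epsilon$ be the sign of the permutation of $S(\bar k)$ by Frobenius. Then $(-1)^{|S_m|}=(-1)^{\deg S}\epsilon^m$. Hence
\[
\nu_m=\sum_in_i\beta_i^m\qquad(m\ge1),
\]
with distinct nonzero complex numbers $\beta_i$ and nonzero integers $n_i$. The following proposition completes the proof of Theorem \ref{thm:main}.

\subsection{The eigenvalues}
Let $\alpha_j$ be the eigenvalues of $F$ on $\sH$. Let $\Lambda\subset\C^\times$ be the group generated by $q$, the $\alpha_j$ and all roots of unity.

\begin{prop}
Every $\beta_i$ lies in $\Lambda$ and is a $q$-Weil integer.
\end{prop}

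\begin{proof}
Rewrite \eqref{eq:fixed} as $|W_J|^{-1}$ times a sum over the pairs $(w,t)$ with $t^{q^m}=wt$. By Lemma \ref{lem:local}, the summand depends on $t$ only through the set $\Psi$ of roots of $G_J$ that are trivial on $t$. Its denominator is a polynomial in $q^m$. Its numerator is a polynomial in $q^m$ and the $\alpha_j^m$, with coefficients periodic in $m$.

By inclusion and exclusion, the number of $t$ with given $w$ and $\Psi$ is a fixed integer combination of the orders of the cokernels of $q^m-w^{-1}$ on the groups $X^*(T)/\Z\Psi'$. Here $\Psi'$ runs over $w$-stable sets of roots. Each order is a polynomial in $q^m$, coming from the free quotient, times a periodic function of $m$, coming from the torsion subgroup.

So there is a nonzero polynomial $d$ such that $d(q^m)\nu_m$ is a linear combination of the functions $m\mapsto\beta^m$ with $\beta\in\Lambda$. Let $\nu'_m$ be the sum of the terms $n_i\beta_i^m$ with $\beta_i\notin\Lambda$. Linear independence of exponential functions gives $d(q^m)\nu'_m=0$. Thus $\nu'_m=0$ for large $m$, and there are no such terms.

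The $\alpha_j$ are Weil numbers, so each $\beta_i$ is algebraic and all its conjugates have the same absolute value $q^{w/2}$, for some integer $w$. Finally, $\sum_m\nu_mz^m$ is a rational function with integer Taylor coefficients and with poles at the $\beta_i^{-1}$. By Fatou's lemma, the $\beta_i$ are algebraic integers.
\end{proof}

\section{Computations}\label{sec:examples}

Let $X=\mathbb P^1$, $S=\{\infty\}$ and $R=\emptyset$, with $G$ arbitrary. Then $\sH=0$ and $\tilde\phi=1$, so we may take $c=0$. The space $\cH_J$ is zero unless $J=\emptyset$, and $\Theta_\emptyset=1$ on $\cH_\emptyset=\C$. Formula \eqref{eq:main} gives $\nu_m=0$. This agrees with the fact that the quotient of the building by $G(k[t])$ is a sector.

Now let $G=SL_2$ and $R=\emptyset$. Put $Q(z)=\det(1-zF,\sH)$ and $e=\gcd(2,q-1)$. Theorem \ref{thm:mult} reads
\[
1+(-1)^{|S|}\nu_1=\frac{e\,Q(q)}{1-q^2}+\frac{(q-1-e)\,Q(1)}{2(1-q)}+\frac{(q+1-e)\,Q(-1)}{2(1+q)}+Q(1).
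\]
The first three terms come from the central, split and nonsplit classes. The last comes from $J=\emptyset$.

Table \ref{tab} lists the values for $n$ rational points of $\mathbb P^1$, where $Q(z)=(1-z)^{n-1}$. In every entry the denominators cancel and the coefficients are integers, as Theorem \ref{thm:main} requires. For $n=3$ and odd $q$, the value $1$ matches the Legendre family of elliptic curves.

\begin{table}[h]
\caption{The count $\nu_1$ for $SL_2$ and $n$ rational points of $\mathbb P^1$.}\label{tab}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|}
\hline
$n$ & $q$ odd & $q$ even\\
\hline
$1,2$ & $0$ & $0$\\
$3$ & $1$ & $0$\\
$4$ & $2q-3$ & $q$\\
$5$ & $2q^2-8q+7$ & $q^2-4q$\\
\hline
\end{tabular}
\end{table}

\begin{thebibliography}{BFKM}

\bibitem[AB]{AB} M. Atiyah and R. Bott, \emph{A Lefschetz fixed point formula for elliptic complexes II}, Ann. of Math. 88 (1968).

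\bibitem[BFKM]{BFKM} R. Bezrukavnikov, M. Finkelberg, D. Kazhdan and C. Morton-Ferguson, \emph{Modular reduction of complex representations of finite reductive groups}, arXiv preprint (2025).

\bibitem[BT]{BT} A. Borel and J. Tits, \emph{\'El\'ements unipotents et sous-groupes paraboliques de groupes r\'eductifs I}, Invent. Math. 12 (1971).

\bibitem[BK]{BK} M. Borovoi and T. Kaletha, \emph{Galois cohomology of reductive groups over global fields}, arXiv preprint (2023).

\bibitem[Br]{Br} K. S. Brown, \emph{Complete Euler characteristics and fixed-point theory}, J. Pure Appl. Algebra 24 (1982).

\bibitem[Ch]{Ch} L. Chastkofsky, \emph{Projective characters for finite Chevalley groups}, J. Algebra 69 (1981).

\bibitem[D]{D} P. Deligne, \emph{Comptage de faisceaux $\ell$-adiques}, Ast\'erisque 369 (2015).

\bibitem[DF]{DF} P. Deligne and Y. Flicker, \emph{Counting local systems with principal unipotent local monodromy}, Ann. of Math. 178 (2013).

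\bibitem[Dr]{Dr} V. Drinfeld, \emph{The number of two-dimensional irreducible representations of the fundamental group of a curve over a finite field}, Funct. Anal. Appl. 15 (1981).

\bibitem[Dw]{Dw} B. Dwork, \emph{On the rationality of the zeta function of an algebraic variety}, Amer. J. Math. 82 (1960).

\bibitem[Fl]{Fl} Y. Flicker, \emph{Counting rank two local systems with at most one, unipotent, monodromy}, Amer. J. Math. 137 (2015).

\bibitem[Fu]{Fu} T. Fukayama, \emph{The number of cuspidal representations over a function field and its behavior under base changes}, arXiv preprint.

\bibitem[GL]{GL} D. Gaitsgory and J. Lurie, \emph{Weil's conjecture for function fields}, Ann. of Math. Studies 199, Princeton University Press, 2019.

\bibitem[Gi]{Gi} P. Gille, \emph{Unipotent subgroups of reductive groups in characteristic $p>0$}, Duke Math. J. 114 (2002).

\bibitem[Gra]{Gra} D. Grayson, \emph{Finite generation of $K$-groups of a curve over a finite field (after Daniel Quillen)}, Lecture Notes in Math. 966, Springer, 1982.

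\bibitem[G1]{G1} B. Gross, \emph{On the motive of a reductive group}, Invent. Math. 130 (1997).

\bibitem[G2]{G2} B. Gross, \emph{Irreducible cuspidal representations with prescribed local behavior}, Amer. J. Math. 133 (2011).

\bibitem[GP]{GP} B. Gross and D. Pollack, \emph{On the Euler characteristic of the discrete spectrum}, J. Number Theory 110 (2005).

\bibitem[H1]{H1} G. Harder, \emph{Minkowskische Reduktionstheorie \"uber Funktionenk\"orpern}, Invent. Math. 7 (1969).

\bibitem[H2]{H2} G. Harder, \emph{\"Uber die Galoiskohomologie halbeinfacher algebraischer Gruppen III}, J. Reine Angew. Math. 274/275 (1975).

\bibitem[H3]{H3} G. Harder, \emph{Die Kohomologie $S$-arithmetischer Gruppen \"uber Funktionenk\"orpern}, Invent. Math. 42 (1977).

\bibitem[J]{J} J. C. Jantzen, \emph{Zur Reduktion modulo $p$ der Charaktere von Deligne und Lusztig}, J. Algebra 70 (1981).

\bibitem[Ko]{Ko} R. Kottwitz, \emph{Tamagawa numbers}, Ann. of Math. 127 (1988).

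\bibitem[L\"u]{Lu} W. L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem[Ro]{Ro} Z. Rosengarten, \emph{Tamagawa numbers and other invariants of pseudoreductive groups over global function fields}, Algebra Number Theory 15 (2021).

\bibitem[Se]{Se} J.-P. Serre, \emph{Cohomologie des groupes discrets}, Ann. of Math. Studies 70, Princeton University Press, 1971.

\bibitem[St]{St} R. Steinberg, \emph{On a theorem of Pittie}, Topology 14 (1975).

\bibitem[Th]{Th} N. Q. Th\u{a}ng, \emph{On Galois cohomology and weak approximation of connected reductive groups over fields of positive characteristic}, Proc. Japan Acad. Ser. A 87 (2011).

\bibitem[Y1]{Y1} H. Yu, \emph{Comptage des syst\`emes locaux $\ell$-adiques sur une courbe}, Ann. of Math. 197 (2023).

\bibitem[Y2]{Y2} H. Yu, \emph{Number of cuspidal automorphic representations and Hitchin's moduli spaces}, arXiv preprint.

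\end{thebibliography}

\end{document}
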